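\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{caution}[theorem]{Caution}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title{Calabi--Yau structures on simply connected spin 6-manifolds and the Betti numbers of threefolds with $c_1=c_2=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that every closed, simply connected, spin 6-manifold with torsion-free homology and $b_3\geq 6$ has a complex structure with trivial canonical bundle. There is no restriction on the second Betti number, the cubic form or the Pontryagin class. The complex structure can be chosen so that the manifold contains no compact complex surface. As an application we answer a problem of Peternell in the range $b_1=0$, $b_3\geq 6$: threefolds of algebraic dimension zero with $c_1=c_2=0$ realize every $b_2$ and every even $b_3\geq 6$, hence every even Euler number. The proof glues two rational threefolds along a K3 surface, smooths the union, and then adjusts the topology by flops.
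\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{INTRODUCTION}

Closed, simply connected, spin 6-manifolds with torsion-free homology were classified by Wall \cite{Wall}. The invariants are the third Betti number, the cubic form on $H^2$ and the first Pontryagin class. All these manifolds are almost complex. Whether they are complex is a special case of a problem of Yau \cite[Problem 52]{Yau}, and the question of which invariants come from complex threefolds was studied by Okonek and Van de Ven \cite{OV}. We look for complex structures of the following kind.

\begin{definition}
A \emph{Calabi--Yau threefold} is a compact connected complex manifold of dimension three whose canonical bundle is holomorphically trivial. It is not assumed to be K\"ahler.
\end{definition}

Several families are known. The conifold transitions of Clemens and Friedman give Calabi--Yau structures on $\#_l(S^3\times S^3)$ for $l\geq 2$, see \cite{Friedman,LT}. Principal elliptic bundles give complex structures on $\#_{l-1}(S^2\times S^4)\,\#_l(S^3\times S^3)$, see \cite{GGP}. Hashimoto and Sano \cite{HS} found simply connected Calabi--Yau threefolds with arbitrarily large $b_2$; see also the survey \cite{Lee2}. More recently Alp\"oge constructed a complex structure on $S^6$, see \cite{Engel}, and related torus fibrations appear in \cite{Yang,Via}. As far as we know, no earlier construction allows one to prescribe Wall's invariants.

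Even the Betti numbers are poorly understood. Peternell \cite[Problem 6.3]{Pet} asks which Betti numbers a compact complex threefold with $c_1=c_2=0$ can have, and suggests the stronger version in which the algebraic dimension is zero. His reason is that a complex structure of algebraic dimension zero on $S^6$ with a smooth divisor would produce such threefolds with arbitrarily large Euler number.

Here is a rough picture of our approach. If $C$ is a smooth rational curve with normal bundle $\OO(-1)^{2}$ in a Calabi--Yau threefold, then the flop of $C$ keeps the Betti numbers and changes the cubic form by
$$
x^3\ \longmapsto\ x^3-(x\cdot C)^3 .
$$
Cubes of linear forms span all cubic forms. We can therefore hope to reach any cubic form, provided that we start from a threefold with many \emph{disjoint} such curves in many homology classes. The difficulty is that creating the curves usually changes the threefold: it raises $b_3$, and it moves the cubic form that we are trying to correct. We construct a sequence of threefolds whose Wall invariants are \emph{constant}, while the number of available curves in each required class tends to infinity. This leads to the following results.

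\begin{theorem}[See Theorem \ref{main} below]\label{introA}
Let $M$ be a closed, oriented, simply connected, spin 6-manifold with torsion-free homology and $b_3(M)\geq 6$. Then $M$ is diffeomorphic, preserving orientation, to a Calabi--Yau threefold which contains no compact complex surface.
\end{theorem}

\begin{theorem}[See Corollary \ref{pet} below]\label{introB}
For all $k\geq 0$ and $l\geq 3$ there is a simply connected compact complex threefold of algebraic dimension zero with
$$
c_1=c_2=0,\qquad b_2=k,\qquad b_3=2l .
$$
\end{theorem}

Our initial threefolds are smoothings of unions of two rational threefolds, as in Kawamata--Namikawa \cite{KN}. The idea of gluing non-projectively, along a K3 surface with two polarizations that are far apart, is due to Hashimoto and Sano \cite{HS}. The computation of $H^2$ of the smoothing follows the pattern of \cite{Lee1,HS}, and the effect of a flop on the cubic form is classical \cite{Friedman}. The new ingredients are a K3 surface of Picard number 20 which keeps $b_3$ fixed, a supply of disjoint flopping curves made from secant lines, and the fact that these flops generate all Wall invariants over $\Z$.

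\begin{remark}
A Calabi--Yau threefold has $b_3\geq 2$. So for manifolds in Wall's class, Theorem \ref{introA} leaves the existence of a Calabi--Yau structure open only for $b_3=2$ and $b_3=4$. Theorem \ref{introB} does not address Peternell's problem when $b_1>0$ or $b_3\leq 4$.
\end{remark}

Section \ref{review} recalls Wall's theorem, flops and the smoothing theorem. Section \ref{construction} contains the construction: the K3 surface in Section \ref{secK3}, the secant lines in Section \ref{seclines}, a rational threefold in Section \ref{secY}, the smoothings in Section \ref{secsmooth} and the flops in Section \ref{secflop}. Section \ref{applications} gives applications, and Section \ref{further} describes the cases that remain. Appendix \ref{app} proves the lemma on integer-valued polynomials that we need.

\section{A REVIEW OF 6-MANIFOLDS, FLOPS AND SMOOTHINGS}\label{review}

Homology and cohomology have integer coefficients unless stated otherwise.

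\subsection{Wall's invariants}

\begin{definition}
A \emph{Wall manifold} is a closed, oriented, simply connected, spin, smooth 6-manifold $M$ with torsion-free homology. For $x\in H^2(M)$ we put
$$
w_M(x)=\frac{x^3}{6}-\frac{p_1(M)\,x}{24}.
$$
For a lattice $A$, let $W(A)$ be the group of odd polynomial functions of degree at most $3$ on $A$ which take integer values.
\end{definition}

The polynomial $w_M$ determines the trilinear form on $H^2(M)$ and the class $p_1(M)$. We use Wall's classification in the following form.

\begin{theorem}[{\cite[Theorem 5]{Wall}}]\label{wall}
If $M$ is a Wall manifold, then $b_3(M)$ is even and $w_M\in W(H^2(M))$. Two Wall manifolds $M$ and $M'$ are diffeomorphic, preserving orientation, if $b_3(M)=b_3(M')$ and some isomorphism $H^2(M)\cong H^2(M')$ carries $w_M$ to $w_{M'}$.
\end{theorem}

By Poincar\'e duality, a closed simply connected 6-manifold has torsion-free homology as soon as $H_2$, or equivalently $H^3$, is torsion-free. If a Calabi--Yau threefold $X$ is a Wall manifold, then $p_1=-2c_2$, so
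$$
w_X(x)=\chi(X,x):=\int_X e^x\,\mathrm{td}(X).
$$

\subsection{Blow-ups and flops}

\begin{lemma}\label{normal}
Let $R$ and $C$ be smooth curves in a smooth threefold, meeting in finitely many points with distinct tangent lines. After blowing up $C$, the normal bundle of the strict transform of $R$ is the sheaf of those sections of $N_R$ whose value at each $p\in R\cap C$ lies in the image of $T_pC$.
\end{lemma}

\begin{proof}
Locally $R=\{y=z=0\}$ and $C=\{x=z=0\}$. The blow-up has coordinates $(x,y,z/x)$ along the strict transform. Hence the new normal bundle is generated by $\partial_y$ and $x\partial_z$.
\end{proof}

A \emph{$(-1,-1)$-curve} is a smooth rational curve with normal bundle $\OO(-1)^2$. Its blow-up has exceptional divisor $E=\PP^1\times\PP^1$ with normal bundle $\OO(-1,-1)$. Contracting the other ruling of $E$ gives a complex manifold, the \emph{flop}. No projectivity is needed. We write
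$$
\beta(y)=\frac{y^3-y}{6}.
$$

\begin{lemma}[Flop formula]\label{flop}
Let $X$ be a Calabi--Yau threefold which is a Wall manifold, and let $X'$ be its flop along disjoint $(-1,-1)$-curves $R_1,\dots,R_N$. Then $X'$ is a Calabi--Yau threefold and a Wall manifold with the same Betti numbers. Under the natural isomorphism $H^2(X')\cong H^2(X)$ we have
$$
w_{X'}(x)=w_X(x)-\sum_{j}\beta(x\cdot R_j).
$$
If $X$ contains no compact surface, then neither does $X'$.
\end{lemma}

\begin{proof}
It suffices to treat one curve $R$. The manifolds $X$ and $X'$ agree outside 2-spheres, which have real codimension $4$. So they have the same $\pi_1$, $H_2$, $H^2$ and Euler number. The volume form extends to $X'$ by Hartogs' theorem, and it has no zeros because it has none in codimension one. Surfaces in $X$ and $X'$ correspond through the common blow-up $\widetilde X$.

Both sides of the formula are odd in $x$, so we may assume $m=x\cdot R\geq 0$. The class on $X'$ corresponding to $x$ pulls back to $x+mE$ on $\widetilde X$, and $\chi$ is unchanged by pull-back to a blow-up. Therefore
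$$
w_{X'}(x)-w_X(x)=\sum_{j=1}^m\chi\bigl(E,\OO(m-j,-j)\bigr)=\sum_{j=1}^m(m-j+1)(1-j)=-\beta(m). \qedhere
$$
\end{proof}

\subsection{The smoothing theorem}

Let $X_1$ and $X_2$ be smooth projective rational threefolds, and let $D$ be a K3 surface embedded in each of them as an anticanonical divisor. Let $X_0=X_1\cup_D X_2$ be the normal crossing union. Its dualizing sheaf is trivial, since it is trivial on both components and $D$ is connected. The sequence $0\to\OO_{X_0}\to\OO_{X_1}\oplus\OO_{X_2}\to\OO_D\to 0$ gives $H^1(\OO_{X_0})=H^2(\OO_{X_0})=0$.

\begin{theorem}[{\cite[Theorem 4.2]{KN}, \cite[Section 2]{HS}}]\label{KN}
If $N_{D/X_1}\otimes N_{D/X_2}\cong\OO_D$, then there are a complex manifold $\XX$ and a proper flat map $f:\XX\to\Delta$ to a disc, whose central fiber is $X_0$ and whose other fibers are smooth.
\end{theorem}

\begin{caution}
The union $X_0$ is not assumed to be projective. Only its components have to be, and this is the form in which the theorem is stated and used in \cite{HS}.
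\end{caution}

We write $V_t=f^{-1}(t)$ for $t\neq 0$. After shrinking $\Delta$ we have the following standard facts.
\begin{enumerate}
\item[(S1)] $\XX$ deformation retracts onto $X_0$. The resulting map $V_t\to X_0$ is a homeomorphism over $X_0\setminus D$ and a circle bundle over $D$. Thus $V_t$ is obtained by gluing the complements of tubular neighborhoods of $D$ in $X_1$ and $X_2$ along their boundary circle bundles \cite{Clemens}.
\item[(S2)] By semicontinuity, $H^1(\OO)$ and $H^2(\OO)$ vanish on all fibers, hence on $\XX$. So $\mathrm{Pic}(\XX)=H^2(\XX)=H^2(X_0)$ and $\mathrm{Pic}(V_t)=H^2(V_t)$. In particular the canonical bundles of $\XX$ and $V_t$ are trivial.
\end{enumerate}

\section{THE CONSTRUCTION AND THE REALIZATION THEOREM}\label{construction}

Throughout this section we fix integers $k\geq 0$ and $g\geq 1$, and we put $d=k+17$. The threefolds will have $b_2=k$ and $b_3=2g+4$.

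\subsection{A K3 surface of Picard number 20}\label{secK3}

Let $L$ be the lattice with basis $e_1,\dots,e_{18}$ and form
$$
\langle e_i,e_i\rangle=q_i,\qquad \langle e_i,e_{i+1}\rangle=1,\qquad \langle e_i,e_j\rangle=0\ \text{ for } |i-j|\geq 2 .
$$
We write $|\lambda|^2=\langle\lambda,\lambda\rangle$, and we put
$$
\lambda_0=4e_{17}-(e_2+e_3+\dots+e_{14})-(k+1)e_{15}-e_{16}.
$$
We choose the $q_i$ to be even, at least $45d^2+2$, and such that
\begin{equation}\label{cong}
\begin{gathered}
q_{16}\equiv 2 \pmod{6d},\qquad q_{17}\equiv -4 \pmod{2d},\qquad q_{18}\equiv 4 \pmod 8,\\
|\lambda_0|^2\equiv 2-2g \pmod{32}.
\end{gathered}
\end{equation}
The last condition can be met by the choice of $q_2$, because $|\lambda_0|^2-q_2$ is an even number independent of $q_2$. For $\lambda=\sum a_ie_i\neq 0$ we have
\begin{equation}\label{min}
|\lambda|^2\geq\sum(q_i-2)a_i^2\geq 45d^2 .
\end{equation}

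Let $\Lambda=\Z\oplus L\oplus\Z$, with the even form of signature $(1,19)$
$$
(m,\lambda,c)\cdot(m',\lambda',c')=mc'+m'c-\langle\lambda,\lambda'\rangle .
$$
Put $F=(0,0,1)$. Then $x=(m,\lambda,c)$ satisfies $x\cdot F=m$. For $x'=(m',\lambda',c')$ a direct computation gives
\begin{equation}\label{dist}
2mm'\,(x\cdot x')=|m'\lambda-m\lambda'|^2+m'^2\,x^2+m^2\,x'^2 .
\end{equation}

\begin{lemma}
There is a projective K3 surface $D$ with $\mathrm{Pic}(D)=\Lambda$ on which $F$ is nef.
\end{lemma}

\begin{proof}
Deleting the first row and the last column of the Gram matrix of $L$ leaves a triangular matrix with ones on the diagonal. So the discriminant group of $\Lambda$ is cyclic. By \cite[Corollary 1.12.3]{Nik}, an even lattice of signature $(1,19)$ whose discriminant group has fewer than $22-20=2$ generators embeds primitively in the K3 lattice. The orthogonal complement is positive definite of rank $2$, and the surjectivity of the period map gives $D$. After changing the marking by reflections and a sign, $F$ is nef \cite[Chapter 8]{Huy}.
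\end{proof}

An irreducible curve on $D$ has square at least $-2$. So \eqref{min} implies:
\begin{equation}\label{vertical}
\text{an irreducible curve } Z\subset D \text{ with } Z\cdot F=0 \text{ has class in } \Z F .
\end{equation}

\begin{definition}
A vector $x=(m,\lambda,c)\in\Lambda$ is \emph{reduced} if $1\leq m\leq 3d$ and $\lambda$ has order $m$ in $L/mL$.
\end{definition}

\begin{lemma}[Linear systems on $D$]\label{linsys}
Let $x=(m,\lambda,c)$ be reduced.
\begin{enumerate}
\item If $x^2=-2$, then $x$ is the class of a smooth rational curve.
\item If $x^2\geq 0$ and $m\geq 4$, then $|x|$ is base point free, and its general member is a smooth irreducible curve of genus $x^2/2+1$.
\item If $x^2=4$ and $m\geq 4$, then $|x|$ embeds $D$ in $\PP^3$ as a quartic containing no line.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'=(m',\lambda',c')$ with $m'>0$. If $m'\lambda=m\lambda'$, then $m$ divides $m'$. Together with \eqref{min} this leaves two cases:
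$$
\text{(I)}\quad |m'\lambda-m\lambda'|^2\geq 5m^2,\qquad\qquad \text{(II)}\quad x'=ax+bF \text{ with integers } a\geq 1,\ b .
$$

1. By Riemann--Roch $x$ is effective. Since $x^2<0$, it has a component $x'$ with $x\cdot x'<0$. This is a smooth rational curve, and $0<m'\leq m$ by \eqref{vertical}. In case (I), equation \eqref{dist} gives $x\cdot x'>0$, a contradiction. So $x'=x+bF$, and comparing squares gives $b=0$.

2 and 3. First let $x'$ be the class of a smooth rational curve. In case (I) we get
$$
2mm'(x\cdot x')\geq 3m^2+m'^2x^2 .
$$
Hence $x\cdot x'>0$, and $x\cdot x'\geq\sqrt{12}$ if $x^2=4$. In case (II), the equation $x'^2=-2$ reads $a(ax^2/2+bm)=-1$. So $a=1$ and $2m$ divides $x^2+2$. Then $x^2\geq 6$ and $x\cdot x'=x^2/2-1>0$. Thus $x$ is nef, it is ample if $x^2>0$, and no smooth rational curve has degree one if $x^2=4$.

If $x^2=0$, then $|x|$ is an elliptic pencil, since a reduced vector is primitive. Suppose $x^2>0$, and let $x'$ be the class of an irreducible curve with $x'^2=0$. If $m'=0$, then $x\cdot x'\geq m$ by \eqref{vertical}. In case (I), $2mm'(x\cdot x')\geq 5m^2+2m'^2$, so $x\cdot x'\geq\sqrt{10}$. In case (II), $x\cdot x'=ax^2/2=-bm$ is a positive multiple of $m$. So always $x\cdot x'\geq 3$. By Saint-Donat's theorems \cite{SD} (see \cite[Chapter 2]{Huy}), an ample class with this property is base point free, and it is very ample if its square is $4$. Bertini's theorem completes the proof.
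\end{proof}

By \eqref{cong}, the vector
$$
H=\Bigl(d,\ e_{17},\ \frac{q_{17}+4}{2d}\Bigr)
$$
lies in $\Lambda$. It is reduced of square $4$, and we use it to regard $D$ as a quartic in $\PP^3$ without lines. Degrees of curves refer to $H$. Finally let
$$
\Lambda'=\Z\oplus(\Z e_1+\dots+\Z e_{16})\oplus\Z\subset\Lambda .
$$
It contains $F$ and no nonzero multiple of $H$.

\subsection{Secant lines}\label{seclines}

The curves that we shall blow up are rigid, so we cannot move them into general position. The next lemma replaces that step.

\begin{lemma}\label{residual}
Let $T$ be an irreducible locally closed curve in the Grassmannian of lines in $\PP^3$. Then there is an irreducible curve $Z\subset D$, whose class is not in $\Lambda'$, such that all but finitely many points of $Z$ lie on lines of $T$.
\end{lemma}

\begin{proof}
The lines in the closure of $T$ sweep out a surface $\Sigma\neq D$. The divisor $\Sigma|_D$ has class $(\deg\Sigma)H\notin\Lambda'$, so it has a component $Z$ with class outside $\Lambda'$. The closure adds finitely many lines to $T$, and each of them meets $D$ in at most four points.
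\end{proof}

\begin{lemma}[Lines meeting three curves]\label{lines}
Let $S,S'\subset D$ be smooth irreducible curves, possibly equal, of degree greater than $8$ and with classes in $\Lambda'$. There is a constant $\delta(S,S')\geq 4\max(\deg S,\deg S')$ with the following property.

Let $S''\subset D$ be a smooth irreducible curve of degree greater than $\delta(S,S')$. Let $\CC\subset D$ be a finite union of irreducible curves with classes in $\Lambda'$, among them $S$, $S'$ and $S''$. Then there are infinitely many lines which meet $D$ in four distinct points
$$
p_1\in S,\qquad p_2\in S',\qquad p_3\in S'',\qquad p_4\notin\CC
$$
such that each of $p_1,p_2,p_3$ lies on only one component of $\CC$, and the tangent lines of $S$ at $p_1$ and of $S'$ at $p_2$ are skew. A given point $p_3$ occurs for only finitely many of these lines.
\end{lemma}

\begin{proof}
Let $U\subset S\times S'$ be the open set of pairs with skew tangent lines. It is nonempty. Indeed $S'$ is not planar, so the projection from a tangent line of $S$ is nonconstant on $S'$, hence unramified at a general point.

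Let $G$ be the smooth threefold of triples $(p_1,p_2,p)$, where $(p_1,p_2)\in U$ and $p\neq p_1,p_2$ lies on the line through $p_1$ and $p_2$. The map $\epsilon:G\to\PP^3$, $(p_1,p_2,p)\mapsto p$, is \'etale, because the two tangent lines span $\PP^3$. Apply Lemma \ref{residual} to the lines given by some curve in $U$. One of these lines passes through a point of $D\setminus(S\cup S')$, so the open set $\epsilon(G)$ meets $D$. Hence $D\setminus\epsilon(G)$ contains only finitely many curves. Let $\delta(S,S')$ be the maximum of their degrees, of $4\deg S$ and of $4\deg S'$.

Now $\epsilon^{-1}(S'')$ is nonempty and \'etale over $S''$. Let $T$ be an irreducible component of it, and write $p_3=p$. Then $p_3$ is nonconstant on $T$. If $p_1$ were constant, then $S''$ would lie on the cone over $S'$ with vertex $p_1$, and B\'ezout's theorem would give $\deg S''\leq 4\deg S'$. So $p_1$ is nonconstant, and likewise $p_2$. After removing finitely many points from $T$, each of $p_1,p_2,p_3$ lies on only one component of $\CC$.

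The map from $T$ to the Grassmannian has finite fibers. Lemma \ref{residual} gives a curve $Z\not\subset\CC$, and infinitely many of our lines pass through points $p_4\in Z\setminus\CC$. The last assertion holds because $\epsilon$ has finite fibers.
\end{proof}

\subsection{The threefold $Y$ and its rulings}\label{secY}

For $\lambda\in L$ put $s(\lambda)=(1,\lambda,|\lambda|^2/2-1)$. By Lemma \ref{linsys}, the following $k+18$ classes are represented by smooth rational curves:
\begin{itemize}
\item the fourteen classes $s(0)$, $s(e_1)$, $s(e_2)$, $s(e_1+e_2)$, $s(e_3-2e_1-e_2)$, $s(e_4),\dots,s(e_{12})$;
\item the class $\bigl(3d,\ e_{16},\ (q_{16}-2)/6d\bigr)$;
\item the classes $S_a=s(e_{15}+N_ae_4)$ for $0\leq a\leq k$;
\item the classes $S_{k+1}=s(e_{13}+N_{k+1}e_4)$ and $S_{k+2}=s(e_{14}+N_{k+2}e_4)$.
\end{itemize}
Here the $N_a$ are multiples of $16$. By \eqref{dist}, $\deg S_a\to\infty$ as $N_a\to\infty$. So we can choose $N_0,N_1,\dots$ successively such that
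$$
\deg S_c>8,\qquad \deg S_c>\delta(S_a,S_b)\quad\text{for all } a\leq b<c .
$$
Then the curves are distinct. We call them the \emph{centers} and list them as $C_1,\dots,C_{k+18}$.

We have $s(e_1+e_2)+s(0)-s(e_1)-s(e_2)=F$. It follows that the first fourteen classes form a basis of $\Z\oplus(\Z e_1+\dots+\Z e_{12})\oplus\Z$, and that the centers generate $\Lambda'$.

Let $Y\to\PP^3$ be obtained by blowing up $C_1,\dots,C_{k+18}$ in turn, each regarded as a curve on the strict transform of $D$. This strict transform is isomorphic to $D$ and remains anticanonical, and we keep calling it $D$. The group $H^2(Y)$ has a basis consisting of $H$ and the total transforms $E_i$ of the exceptional divisors, and $E_i|_D=C_i$. So the image of $H^2(Y)$ in $H^2(D)$ is $\Lambda'\oplus\Z H$. Put
$$
A=\ker\bigl(H^2(Y)\to H^2(D)\bigr).
$$
For $\alpha\in A$, let $x_a$ be the coefficient of the exceptional divisor over $S_a$. Looking at the coordinates $e_{13},\dots,e_{17}$, we see that the coefficient of $H$ in $\alpha$ is zero, that $x_{k+1}=x_{k+2}=0$, and that $\alpha\mapsto(x_0,\dots,x_k)$ is an isomorphism
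\begin{equation}\label{Ak}
A\cong\{(x_0,\dots,x_k)\in\Z^{k+1}: x_0+\dots+x_k=0\}.
\end{equation}

\begin{definition}
A \emph{ruling} of $Y$ is an irreducible open subset $T$ of the Hilbert scheme of $Y$ whose members are smooth rational curves, not contained in $D$, with normal bundle $\OO\oplus\OO(-1)$.
\end{definition}

Such a curve $R$ has $h^0(N_R)=1$ and $h^1(N_R)=0$, so $T$ is a smooth curve. A nonzero section of $N_R$ vanishes nowhere. Hence the map from the universal curve to $Y$ is an immersion, and each point of $Y$ lies on only finitely many members.

Moreover $D\cdot R=-K_Y\cdot R=1$, so $R$ meets $D$ transversally in one point $p$. The map $T\to D$, $R\mapsto p$, is an immersion. Its tangent line at $R$ is spanned by the value of the section of $N_R$ in $N_R|_p\cong T_pD$. We call the closure of its image the \emph{trace} of $T$.

\begin{proposition}\label{rulings}
There are rulings $T_{abc}$ for $0\leq a\leq b<c\leq k+2$, and $T_a$ for $0\leq a\leq k$, with the following properties.
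\begin{enumerate}
\item A class $\alpha\in A$ has degree $x_a+x_b+x_c$ on the members of $T_{abc}$, and degree $-x_a$ on those of $T_a$.
\item The trace $Z$ of each of these rulings satisfies $Z\cdot F>0$.
\item If $T$ and $T'$ are among these rulings, possibly equal, then some member of $T$ is disjoint from some member of $T'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T_a$ consist of the fibers of $Y\to\PP^3$ over the points of $S_a$ that lie on no other center. This is a ruling with the stated degree. Its trace is $S_a$, and $S_a\cdot F=1$.

Next apply Lemma \ref{lines} to $S_a,S_b,S_c$, with $\CC$ the union of the centers. The lines meet $D$ in four distinct points, hence transversally. We compute the normal bundle of a strict transform by Lemma \ref{normal}. Since the two tangent lines are skew, the conditions at $p_1$ and $p_2$ turn $\OO(1)^2$ into $\OO^2$. The condition at $p_3$ then gives $\OO\oplus\OO(-1)$. These curves have the same class, so infinitely many of them belong to one ruling $T_{abc}$. It has the stated degree.

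Every member of $T_{abc}$ has degree one with respect to $H$, so it is the strict transform of a line. The closure of the union of these lines contains infinitely many points $p_3$, hence contains $S_c$. As $\deg S_c>8$, this surface is neither a plane nor a quadric.

Lemma \ref{residual} gives a curve $Z$ with class outside $\Lambda'$, almost all of whose points lie on these lines. Since $Y\to\PP^3$ is an isomorphism away from the centers, $Z$ is the trace of $T_{abc}$. By \eqref{vertical}, $Z\cdot F>0$.

For 3, suppose that every member of $T$ meets every member of $T'$. Each point lies on finitely many members of $T'$. So every $R\in T$ has infinitely many points which lie on members of $T'$ other than $R$. In particular $T$ and $T'$ sweep out the same surface. If it is an exceptional divisor, then $T=T'=T_a$ for some $a$, but distinct members of $T_a$ are disjoint. Otherwise its image in $\PP^3$ contains two distinct lines through a general point. It is classical that such a surface is a plane or a quadric, and we have excluded this.
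\end{proof}

\subsection{Smoothings with fixed Wall invariants}\label{secsmooth}

Exactly $d$ centers have intersection number $1$ with $F$, and the remaining one has $3d$. So the normal bundle of $D$ in $Y$ has class
$$
P=4H-\sum C_i=(0,\lambda_P,c_P),\qquad \lambda_P=\lambda_0-\Bigl(\sum N_a\Bigr)e_4 ,
$$
for some integer $c_P$. Since $16$ divides $\sum N_a$, we have
\begin{equation}\label{lamP}
|\lambda_P|^2\equiv 2-2g\pmod{32},\qquad \langle e_1,\lambda_P\rangle=-1,\qquad \langle e_{18},\lambda_P\rangle=4 .
\end{equation}
For $u\in\Z e_1+\dots+\Z e_{17}$ define
$$
H_u=\Bigl(4,\ e_{18}+4u,\ \frac{|e_{18}+4u|^2+4}{8}\Bigr),\qquad \Gamma_u=4H_u+P .
$$
These vectors lie in $\Lambda$ by \eqref{cong}. The vector $H_u$ is reduced of square $4$, and
\begin{equation}\label{basis}
\Lambda=\Lambda'\oplus\Z H\oplus\Z H_u .
\end{equation}
The vector $\Gamma_u$ is reduced as well, because $\Gamma_u\cdot F=16$ and its $e_2$-coordinate is odd. We call $u$ \emph{admissible} if $\Gamma_u^2=2g-2$.

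\begin{lemma}\label{admissible}
There are infinitely many admissible $u$. If $Z\subset D$ is a curve with $Z\cdot F>0$, then $\Gamma_u\cdot Z\to\infty$ as $u\to\infty$ through admissible vectors.
\end{lemma}

\begin{proof}
We compute
$$
\Gamma_u^2=64+8H_u\cdot P+P^2=32\bigl(1+c_P-\langle u,\lambda_P\rangle\bigr)-|\lambda_P|^2 .
$$
By \eqref{lamP}, admissibility prescribes an integer value for $\langle u,\lambda_P\rangle$, and this linear form maps a lattice of rank $17$ onto $\Z$. The second assertion follows from \eqref{dist}, since $L$ is positive definite.
\end{proof}

Let $u$ be admissible and let $\Gamma\in|\Gamma_u|$ be a smooth irreducible curve. It exists by Lemma \ref{linsys} and has genus $g$. Let $X_1$ be the blow-up of $Y$ along $\Gamma$, and let $X_2=\PP^3$, with $D$ embedded by $H_u$. The normal bundles of $D$ are $P-\Gamma_u=-4H_u$ and $4H_u$. So Theorem \ref{KN} gives a smoothing $f:\XX\to\Delta$ of $X_1\cup_DX_2$, with Calabi--Yau fibers $V_t$.

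\begin{proposition}[The topology of $V_t$]\label{topology}
The threefold $V_t$ is a Wall manifold with $b_3=2g+4$. There is a natural isomorphism $H^2(V_t)\cong A$, under which $w_{V_t}$ is the function
$$
w_0(\alpha)=\chi(Y,\alpha)-1 .
$$
In particular, $w_0$ lies in $W(A)$ and does not depend on $u$ or $\Gamma$.
\end{proposition}

\begin{proof}
Since $X_i$ is simply connected, $\pi_1(X_i\setminus D)$ is normally generated by a meridian of $D$. In $X_1$ the meridian is trivial, because a fiber over $\Gamma$ is a sphere meeting $D$ transversally in one point. By (S1) and van Kampen's theorem, $V_t$ is simply connected.

By \eqref{basis}, the image of $H^2(X_1)\oplus H^2(X_2)$ in $H^2(D)$ is the primitive sublattice $\Lambda$. The Mayer--Vietoris sequence shows that $H^2(X_0)$ consists of the pairs of classes that agree on $D$. It also shows that $H^3(X_0)$ is an extension of $H^3(X_1)\cong\Z^{2g}$ by $H^2(D)/\Lambda$. So $H^3(X_0)$ is torsion-free.

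We embed $A$ in $H^2(X_0)$ by pulling a class back to $X_1$ and taking zero on $X_2$. Let $\xi=(D,-D)$ be the class of $\OO_{\XX}(X_2)|_{X_0}$. The exceptional divisor over $\Gamma$ has coefficient $-1$ in $\xi$. So modulo $\xi$, every class has a unique representative $(\alpha,bH_u)$ with $\alpha\in H^2(Y)$. Then $\alpha|_D=bH_u$, and \eqref{basis} forces $b=0$. Thus $H^2(X_0)=A\oplus\Z\xi$.

The Leray spectral sequence of $V_t\to X_0$ gives the exact sequence
$$
H^0(D)\to H^2(X_0)\to H^2(V_t)\to H^1(D)=0\to H^3(X_0)\to H^3(V_t)\to H^2(D).
$$
The kernel of $H^2(X_0)\to H^2(V_t)$ is cyclic and contains the primitive class $\xi$, so it equals $\Z\xi$. Hence $H^2(V_t)\cong A$. The sequence also shows that $H^3(V_t)$ is torsion-free, so $V_t$ is a Wall manifold. Its Euler number is
$$
e(X_1)+e(X_2)-2e(D)=\bigl(4+2(k+18)+2-2g\bigr)+4-48=2k-2g-2 ,
$$
and therefore $b_3=2g+4$.

Finally, by (S2), $\alpha\in A$ is the class of a line bundle $\mathcal L_\alpha$ on $\XX$. It is trivial on $X_2$ and on $D$. The Euler characteristic is constant in the family, so
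$$
\chi(V_t,\alpha)=\chi(X_1,\alpha)+\chi(\OO_{X_2})-\chi(\OO_D)=\chi(Y,\alpha)+1-2 . \qedhere
$$
\end{proof}

\begin{proposition}\label{nosurface}
For all but countably many $t$, the threefold $V_t$ contains no compact complex surface.
\end{proposition}

\begin{proof}
We have $\mathrm{Pic}(V_t)=A$, and a surface in $V_t$ defines a nontrivial line bundle with a nonzero section. Fix $\alpha\in A$. The set of $t$ for which $\mathcal L_\alpha$ has a nonzero section on the fiber is analytic in $\Delta$. Since $A$ is countable, it suffices to show that $\alpha=0$ if this set is all of $\Delta$.

In that case $f_*\mathcal L_\alpha$ has positive rank, so $\mathcal L_\alpha$ has a nonzero section on $\XX$. Removing $X_1$ and $X_2$ from its divisor leaves an effective divisor $\mathcal Z$ whose class on $X_0$ is $\alpha+m\xi$ for some $m\in\Z$. The effective divisor $\mathcal Z|_{X_2}$ has degree $-4m$. The image of the effective divisor $\mathcal Z|_{X_1}$ under $X_1\to\PP^3$ has degree $4m$. Hence $m=0$, the divisor $\mathcal Z$ misses $X_2$, and $\mathcal Z|_{X_1}$ is a sum of exceptional divisors disjoint from $D$. But every prime exceptional divisor of $X_1\to\PP^3$ meets $D$. So $\mathcal Z|_{X_1}=0$ and $\alpha=0$.
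\end{proof}

\subsection{Disjoint flopping curves}\label{secflop}

Let $T^1,\dots,T^r$ be the rulings of Proposition \ref{rulings}, and let $Z_1,\dots,Z_r$ be their traces. Let $\varphi_j:A\to\Z$ be the degree on the members of $T^j$.

\begin{proposition}\label{many}
Let $n_1,\dots,n_r$ be nonnegative integers. We can choose $u$ and $\Gamma$ so that, for all small $t\neq 0$, the threefold $V_t$ contains pairwise disjoint $(-1,-1)$-curves $R_{ji}$, where $1\leq j\leq r$ and $1\leq i\leq n_j$, with $\alpha\cdot R_{ji}=\varphi_j(\alpha)$ for all $\alpha\in A$.
\end{proposition}

\begin{proof}
Let $T$ be the disjoint union of the curves $T^j$. The pairs of members that meet form a closed subset of $T\times T$. By part 3 of Proposition \ref{rulings} it has dimension at most one. After removing finitely many points from $T$, its projections to $T$ have finite fibers. So there is a constant $\kappa$ such that every member meets at most $\kappa$ members, itself included. This constant depends only on $Y$ and the rulings.

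By Lemma \ref{admissible} and part 2 of Proposition \ref{rulings}, there is an admissible $u$ with
$$
\Gamma_u\cdot Z_j>\kappa\,(n_1+\dots+n_r)\qquad\text{for all } j .
$$
The system $|\Gamma_u|$ is base point free. So a general member $\Gamma$ is smooth and irreducible, and it meets each $Z_j$ transversally in $\Gamma_u\cdot Z_j$ distinct points. These are smooth points of $Z_j$ and lie in the image of $T^j$. Hence at least $\Gamma_u\cdot Z_j$ members of $T^j$ meet $\Gamma$. Among them we choose $n_j$ members for each $j$, one at a time. Each choice excludes at most $\kappa$ members, so we can keep all the chosen curves pairwise disjoint.

Let $R$ be a chosen member of $T^j$. It meets $D$ only in one point $p\in\Gamma$, and transversally. By Lemma \ref{normal}, the normal bundle of its strict transform $\widetilde R\subset X_1$ is a subsheaf of $N_R$ of degree $-2$. The value at $p$ of a nonzero section of $N_R$ spans $T_pZ_j$, which differs from $T_p\Gamma$. So this subsheaf has no nonzero section, and it is $\OO(-1)^2$.

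We have $D\cdot\widetilde R=-K_{X_1}\cdot\widetilde R=0$, so $\widetilde R$ is disjoint from $D$. Thus $f$ is a submersion along $\widetilde R$. Since $H^1(N_{\widetilde R})=0$, Kodaira's stability theorem \cite{Kod} shows that $\widetilde R$ deforms to the nearby fibers. For small $t$ the deformed curves are still pairwise disjoint $(-1,-1)$-curves, and the degrees of the bundles $\mathcal L_\alpha$ on them are unchanged.
\end{proof}

Now we can prove the main theorem.

\begin{theorem}[Realization, see Theorem \ref{introA} in the Introduction]\label{main}
Let $k\geq 0$, $l\geq 3$ and $w\in W(\Z^k)$. There is a Calabi--Yau threefold $X$ without compact complex surfaces which is a Wall manifold and satisfies
$$
b_3(X)=2l,\qquad (H^2(X),w_X)\cong(\Z^k,w).
$$
Consequently every Wall manifold with $b_3\geq 6$ is diffeomorphic, preserving orientation, to such a threefold.
\end{theorem}

\begin{proof}
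Put $g=l-2$, construct $D$ and $Y$, and identify $\Z^k$ with $A$. The polynomial $w_0$ of Proposition \ref{topology} depends only on $Y$. By \eqref{Ak}, part 1 of Proposition \ref{rulings} and Lemma \ref{monoid}, there are nonnegative integers $n_j$ with
$$
w_0-w=\sum_j n_j\,\beta(\varphi_j).
$$
Only now do we choose $u$ and $\Gamma$, by Proposition \ref{many}. We take $t$ small and outside the countable set of Proposition \ref{nosurface}. Let $X$ be the flop of $V_t$ along all the curves $R_{ji}$. By Lemma \ref{flop} we have $w_X=w$, and $X$ has the other stated properties. The last assertion follows from Theorem \ref{wall}.
\end{proof}

\section{APPLICATIONS}\label{applications}

We begin with Peternell's problem.

\begin{corollary}[See Theorem \ref{introB} in the Introduction]\label{pet}
For all $k\geq 0$ and $l\geq 3$, the manifold
$$
\#_k(S^2\times S^4)\ \#_l(S^3\times S^3)
$$
has a complex structure of algebraic dimension zero with trivial canonical bundle and $c_2=0$ in integral cohomology. In particular, every even integer is the Euler number of a simply connected threefold of algebraic dimension zero with $c_1=c_2=0$.
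\end{corollary}

\begin{proof}
This is a Wall manifold with $b_2=k$, $b_3=2l$ and $p_1=0$, so Theorem \ref{main} applies. We have $2c_2=-p_1=0$, and $H^4$ is torsion-free. A nonconstant meromorphic function would have a surface of poles, so there is none. The Euler number is $2+2k-2l$.
\end{proof}

\begin{remark}
Unbounded $b_2$ alone was already visible in the elliptic bundles of \cite{GGP}, which have Euler number zero and positive algebraic dimension. The cyclic covers in \cite[Section 6.B]{Pet} would have algebraic dimension zero, $c_1=c_2=0$ and Euler number $2m$ for every $m\geq 1$. Corollary \ref{pet} shows that these properties alone give no contradiction.
\end{remark}

Next we determine the cubic forms of Calabi--Yau threefolds.

\begin{corollary}\label{forms}
A symmetric trilinear form $\mu$ on $\Z^k$ with integer values is the cup form of a simply connected Calabi--Yau threefold if and only if $\mu(x,x,y)\equiv\mu(x,y,y)\pmod 2$ for all $x,y$.
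\end{corollary}

\begin{proof}
On a Calabi--Yau threefold, $\chi(x+y)-\chi(x)-\chi(y)=(x^2y+xy^2)/2$ is an integer by the index theorem. Conversely, the congruence says that $x\mapsto\mu(x,x,x)/6$ is a homomorphism $\Z^k\to\Q/\Z$. Subtracting a linear lift gives an element of $W(\Z^k)$, and we apply Theorem \ref{main}.
\end{proof}

Over $\Q$ the hypotheses on spin structures and torsion disappear.

\begin{corollary}
Every closed simply connected 6-manifold with $b_3\geq 6$ has the rational homotopy type of a Calabi--Yau threefold.
\end{corollary}

\begin{proof}
Such manifolds are formal \cite{Miller}. Their rational cohomology ring is determined by $b_3$ and the rational cup form $\mu$ on $H^2$. The integral form $8\mu$ is isomorphic to $\mu$ over $\Q$ and satisfies the congruence of Corollary \ref{forms}. By Theorem \ref{main} it is realized with the given $b_3$.
\end{proof}

\section{FURTHER TOPICS}\label{further}

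\subsection{Small third Betti number}
The holomorphic volume form $\Omega$ of a Calabi--Yau threefold is closed, and $\int\Omega\wedge\overline\Omega\neq 0$. So Theorem \ref{main} cannot hold for $b_3=0$. The value $b_3=4$ corresponds to $g=0$ in our construction. Then $\Gamma$ is rigid, and the transversality argument in Proposition \ref{many} no longer applies. We do not know whether Theorem \ref{main} holds for $b_3=2$ or $b_3=4$.

\subsection{Other 6-manifolds}
A $(-1,-1)$-curve has degree zero with respect to $c_1$. So flops do not change the quadratic form $x\mapsto c_1x^2$. To treat manifolds that are not spin, one would need an additional construction which controls this form. We have also made no attempt to prescribe torsion in homology or a fundamental group.

\appendix

\section{INTEGER-VALUED CUBIC POLYNOMIALS}\label{app}

A flop changes $w_X$ with a definite sign. We therefore need generators of $W(A)$ as a monoid, not only as a group.

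\begin{lemma}\label{monoid}
Let $A=\{(x_0,\dots,x_k)\in\Z^{k+1}:\sum x_a=0\}$, and put $x_{k+1}=x_{k+2}=0$. Every element of $W(A)$ is a linear combination, with nonnegative integer coefficients, of
$$
\beta(x_a+x_b+x_c)\quad(0\leq a\leq b<c\leq k+2)\qquad\text{and}\qquad\beta(-x_a)\quad(0\leq a\leq k).
$$
\end{lemma}

\begin{proof}
Let $\mathcal S\subset W(A)$ be the monoid that these functions generate. From now on all indices lie in $\{0,\dots,k\}$. Since $x_{k+1}=x_{k+2}=0$, the monoid contains
\begin{equation}\label{gens}
\beta(\pm x_a),\quad \beta(2x_a),\quad \beta(x_a+x_b),\quad \beta(2x_a+x_b),\quad \beta(x_a+x_b+x_c)
\end{equation}
for increasing indices $a<b<c$. We shall use the identities
\begin{equation}\label{ident}
\begin{aligned}
y&=\beta(2y)-8\beta(y),\\
yz(y+z)/2&=\beta(y+z)-\beta(y)-\beta(z),\\
y^2z&=\beta(2y+z)-2\beta(y+z)-\beta(2y)+2\beta(y)+\beta(z),\\
vyz&=\beta(v+y+z)-\beta(v+y)-\beta(v+z)-\beta(y+z)+\beta(v)+\beta(y)+\beta(z).
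\end{aligned}
\end{equation}

We first show that all the functions \eqref{gens} lie in the group $\mathcal G=\mathcal S\cap(-\mathcal S)$. Suppose that a combination of elements of $\mathcal S$ with positive integer coefficients lies in the rational span $\mathcal G_\Q$. Then a positive multiple of it lies in $\mathcal G$, so each of its terms has an inverse in $\mathcal S$ and lies in $\mathcal G$.

Since $\beta$ is odd, $\beta(\pm x_a)\in\mathcal G$. The sums
$$
\sum_a\beta(2x_a),\qquad\sum_{a<b}\beta(x_a+x_b),\qquad\sum_{a<b<c}\beta(x_a+x_b+x_c)
$$
are odd symmetric polynomials of degree at most $3$. On $A$ they are therefore rational multiples of $\sum x_a^3=6\sum\beta(x_a)$. So all their terms lie in $\mathcal G$. By \eqref{ident}, $\mathcal G_\Q$ contains $x_a$, $x_a^3$ and $x_a^2x_b+x_ax_b^2$. Modulo $\mathcal G_\Q$ we then have
$$
\sum_{a<b}(b-a)\,\beta(2x_a+x_b)\equiv\sum_{a<b}(b-a)\,x_a^2x_b\equiv-\sum_{a\neq b}a\,x_a^2x_b=\sum_a a\,x_a^3\equiv 0 .
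$$
Hence $\beta(2x_a+x_b)\in\mathcal G$ for $a<b$.

By \eqref{ident}, the group $\mathcal G$ now contains
$$
x_a,\qquad \beta(x_a),\qquad x_ax_b(x_a+x_b)/2,\qquad x_a^2x_b,\qquad x_ax_bx_c
$$
for increasing indices. Let $w\in W(A)$, and write it in the coordinates $x_1,\dots,x_k$ of $A$. Its third differences are integers. So the coefficients of $x_a^3$, of $x_ax_b^2$ and of $x_ax_bx_c$ lie in $\frac16\Z$, $\frac12\Z$ and $\Z$ respectively. After subtracting an element of $\mathcal G$ we may therefore assume that
$$
w=\sum_{1\leq a<b\leq k}c_{ab}\,x_a^2x_b+\sum_{1\leq a\leq k}c_a\,x_a
$$
with rational coefficients. Evaluating at the basis vectors gives $c_a\in\Z$, and evaluating at sums of two of them gives $c_{ab}\in\Z$. So $w\in\mathcal G\subset\mathcal S$.
\end{proof}

\end{document}
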